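# Smith inequalities for Heegaard Floer homology at odd primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p$ be an odd prime. We prove that the dimension of sutured Floer homology over $\mathbb F_p$ does not decrease under regular covers of $p$-power degree. We deduce the same inequality for knot Floer homology and for $\widehat{HF}$ under cyclic branched covers, in arbitrary closed oriented three-manifolds.

## 1. Introduction

Throughout, $p$ is an odd prime, $G=\mathbb Z/p$, and coefficients are in $\mathbb F=\mathbb F_p$. Three-manifolds are connected and oriented. Signs come from the Lie group Pin structures on the Heegaard tori, for which Abouzaid and Manolescu [AM] prove invariance.

### Previous results

For double covers and $\mathbb F_2$ coefficients, the following is known.

* Hendricks [H] proved $\dim\widehat{HFK}(\Sigma_2(K),\tilde K)\ge\dim\widehat{HFK}(S^3,K)$.
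* Lipshitz and Treumann [LT] proposed a cut-and-paste approach through bordered Floer homology, and carried it out in special cases.
* Large [La] extended Hendricks's inequality to null-homologous knots in any closed manifold. He also treated unbranched double covers induced by $\mathbb Z$-covers.
* Hendricks, Lidman and Lipshitz [HLL] proved the inequality for $\widehat{HF}$ of branched double covers.

Much less is known at odd primes. Lidman and Manolescu [LM] proved an inequality, in each $\mathrm{Spin}^c$ structure, for *unbranched* covers between *rational homology spheres*. Karakurt and Lidman [KL] treated Seifert homology spheres branched along singular fibres. Bao, Lawson and Mak [BLM] recently proved a Lagrangian Smith inequality at odd primes, assuming stable normal triviality. They expect Hendricks's results to generalize, but leave this open. For $p=2$, that hypothesis is known to fail for knots in other manifolds [LT, §1].

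### New results

**Theorem A.** Let $\pi:(\tilde M,\tilde\gamma)\to(M,\gamma)$ be a regular cover of balanced sutured manifolds, of degree $d=p^r$. Then
$$\dim SFH(\tilde M,\tilde\gamma)\ge\dim SFH(M,\gamma).$$
More precisely, for every relative $\mathrm{Spin}^c$ structure $\mathfrak s_0$ and every subset $U\subset H_1(M)$,
$$\sum_{\pi_*(\mathfrak t-\pi^*\mathfrak s_0)\in U}\dim SFH(\tilde M,\tilde\gamma,\mathfrak t)\ \ge\sum_{d(\mathfrak s-\mathfrak s_0)\in U}\dim SFH(M,\gamma,\mathfrak s).$$

**Theorem B.** Let $K$ be a knot with a Seifert surface in a closed manifold $Y$, and let $(\tilde Y,\tilde K)$ be the associated $p^r$-fold cyclic branched cover. In every Alexander grading $a$,
$$\dim\widehat{HFK}(\tilde Y,\tilde K,a)\ge\dim\widehat{HFK}(Y,K,a).$$

**Theorem C.** Let $L$ be a link with rationally null-homologous components in a closed manifold $Y$. Let $\tilde Y$ be a cyclic $p^r$-fold cover branched along $L$, in which every meridian generates the deck group. Then
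$$\dim\widehat{HF}(\tilde Y)\ge\dim\widehat{HF}(Y).$$

**Corollary D.** Every regular $p$-fold cover of closed manifolds satisfies $2^{p-1}\dim\widehat{HF}(\tilde Y)\ge\dim\widehat{HF}(Y)$. If the cover is not induced by a $\mathbb Z$-cover, the factor $2^{p-1}$ improves to $p$, which is sharp for $S^3\to L(p,1)$.

There is no restriction on Betti numbers, and non-torsion $\mathrm{Spin}^c$ structures are included. The argument does not apply to $p=2$.

### Method

Zhan [Zh] makes Koszul duality for the strands algebra explicit. He splits the relevant complex by multiplicity and cancels higher multiplicities by a matching at the lowest doubly covered segment. He then writes down a local homotopy in multiplicity one and converts it into $A_\infty$ data.

We use this strategy to make a deck transformation homotopic to the identity. Cut a Heegaard diagram so that the cover becomes trivial. The given cover and the trivial cover are then obtained from one module by twisting with two Koszul-dualizing elements. In multiplicity one, local homotopies show that the two twists have the same Tate homology.

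The comparison with a tensor power goes back to Steenrod, and is central in [LT, La].

## 2. Preliminaries

### 2.1 Tate homology

Complexes are $\mathbb Z/2$-graded. Let $\sigma$ generate $G$. For a $G$-complex $C$, let $T(C)$ be the homology of $(C\oplus\theta C)\otimes\mathbb F(t)$ with differential
$$x\mapsto\partial x+t\theta(\sigma-1)x,\qquad \theta x\mapsto-\theta\partial x+t(1+\sigma+\dots+\sigma^{p-1})x.$$
A *$T$-equivalence* is an equivariant chain map inducing an isomorphism on $T$. We use the following properties.

* **(T1)** $T$ has long exact sequences, commutes with direct sums and increasing unions, and is invariant under equivariant homotopy.
* **(T2)** $T$ vanishes on induced complexes $\mathbb F[G]\otimes C$.
* **(T3)** If $\dim C<\infty$, then $\dim T(C)\le2\dim H(C)$. This follows by specializing to $t=0$.
* **(T4)** If $\dim C<\infty$, then $T(C^{\otimes p})$ has basis $x^{\otimes p},\theta x^{\otimes p}$, where $x$ runs over a homogeneous basis of $H(C)$. Indeed, by (T1) and (T3) we may replace $C$ by $H(C)$, and the other basis tensors form free orbits.
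* **(T5)** Suppose a $T$-equivalence preserves a finite auxiliary grading. Suppose it commutes with equivariant operators $\delta$ that strictly raise this grading and satisfy $(\partial+\delta)^2=0$. Then it is also a $T$-equivalence for $\partial+\delta$. This follows by filtering.

### 2.2 Signs in nice diagrams

A sutured diagram [J] is *nice* if every region missing the boundary is a bigon or a rectangle. By *polygon* we mean an empty embedded bigon or rectangle. Sarkar and Wang [SW, §3] show that a polygon has index one and contributes $\pm1$. They also show that in a nice diagram every positive index-one domain is a polygon.

Nice diagrams are admissible. A nonzero nonnegative periodic domain would be positive along one whole side of some $\alpha$-circle. The bigons and rectangles along that side would then form a component of $\Sigma\setminus\alpha$ missing $\partial\Sigma$, which is impossible.

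We need a formula for the signs. It extends Gallais's formula for grids [G]; compare [OSS]. Order and orient the $n$ curves of each family, and assume $n\ge3$. Regard $\mathrm{Pin}(n)$ as lying in the Clifford algebra with $v^2=|v|^2$. If $u$ lifts $w\in O(n)$ and has parity $|u|$, then
$$uv=(-1)^{|u|}w(v)\,u. \tag{1}$$
Let $L(w)$ be the $\mathbb F$-line spanned by the two lifts $\pm u$ of $w$, with their sum set to zero.

A generator $x$ gives a signed permutation matrix $w_x:\mathbb R^\beta\to\mathbb R^\alpha$, by turning each $\beta$-tangent clockwise to an $\alpha$-tangent. Let $|x|$ be its parity. For a polygon $R$ from $x$ to $y$, let $\nu(R)\in\mathbb R^\alpha$ be the normalized sum of the directions in which its $\alpha$-edges leave $x$. Then $w_y$ is $w_x$ followed by reflection in $\nu(R)^\perp$.

**Lemma 1.** The orientation lines $o_x$ can be identified with $L(w_x)$ so that each polygon $R$ contributes $u\mapsto\epsilon^{|x|}\nu(R)u$. Here $\epsilon=\pm1$ depends only on $n$.

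*Proof.* We use the standard properties of canonical orientations ([S, §11], [AM, §3]). The line $o_x$ depends continuously and functorially on the two tangent Lagrangians with their Spin structures. The nontrivial automorphism of either structure acts by $-1$. The map of lines given by a rigid strip is natural, deformation invariant, and compatible with gluing.

Take all intersections to be orthogonal. The orientation lines then form a local system $o_w$ on $O(n)$. It is equivariant for $\mathrm{Spin}(n)\times\mathrm{Spin}(n)$, acting by change of frames, and so is $L(w)$. The action is transitive on each component, with stabilizer $\mathrm{Spin}(n)\times\{\pm1\}$. The stabilizer acts on both lines by the same character, so the two systems are equivariantly isomorphic.

The strip of a polygon is the product of a standard bigon or rectangle with constant maps. Its contribution therefore depends only on $(w_x,\nu(R))$. It is equivariant under the signed permutations of determinant one of each family of curves, and so is Clifford multiplication.

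These relabellings act transitively on the pairs $(w_x,\nu(R))$ of a given shape and parity. Hence the two maps differ by a sign $\epsilon(\text{shape},|x|)$. The two ends of the moduli space of a disjoint bigon and rectangle cancel, which gives
$$\epsilon(\mathrm{bigon},0)\,\epsilon(\mathrm{rect},1)=\epsilon(\mathrm{rect},0)\,\epsilon(\mathrm{bigon},1).$$

Rescaling by the sign of the permutation underlying $w_x$ changes the signs of rectangles only. Rescaling by the product of the nonzero entries of $w_x$ changes the signs of bigons only. So we may make both even signs $+1$, and then the odd signs agree. ∎

The factor $\epsilon^{|x|}$ changes neither kernel nor image. Thus, for a nice diagram $\mathcal H$,
$$C(\mathcal H)=\bigoplus_xL(w_x),\qquad\partial u=\sum_R\nu(R)u$$
is a chain complex computing $SFH$.

For orthonormal vectors $v_i,v_j,v_l$, put $\nu_{ij}=(v_i-v_j)/\sqrt2$. Expanding gives
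$$\nu_{jl}\nu_{il}=-\nu_{ij}\nu_{jl},\qquad\nu_{ij}\nu_{il}=-\nu_{jl}\nu_{ij}. \tag{2}$$

## 3. A diagram adapted to the cover

The refined inequality in Theorem A is preserved under composition of covers. A $p$-group has a normal series with quotients $G$. So in §§3–6 we assume that $\pi$ has degree $p$ and is classified by $\phi\in H^1(M;G)$.

Let $c\subset\Sigma$ be a union of disjoint oriented proper arcs missing $\beta$. Cutting along $c$ gives a surface $\Sigma'$ with boundary intervals $c^+$, from the left of $c$, and $c^-$, from the right. Order these intervals by the boundary orientation. Thus $c^+$ is ordered like $c$, and $c^-$ oppositely.

The $\alpha$-curves are cut into *pieces*, which are arcs or uncut circles. A point $k\in c\cap\alpha$ gives two endpoints $k^\pm$. Write $a(i)$ for the arc with endpoint $i$.

**Lemma 2.** There are a diagram $\mathcal H$ for $(M,\gamma)$ and a cut $c$ with the following properties.

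1. The class $\phi|_\Sigma$ is dual to $c$.
2. Every component of $\Sigma\setminus(\alpha\cup c)$ and of $\Sigma\setminus(\beta\cup c)$ meets $\partial\Sigma$.
3. Each $\alpha$-circle meets each component of $c$ at most once.
4. There is an integer function $\mathrm{ht}$ on the pieces such that $\mathrm{ht}\,a(i)<\mathrm{ht}\,a(j)$ whenever $i<j$ lie on one interval of $c^\pm$.
5. Every region of $\Sigma'$ missing $\partial\Sigma$ is a disc with at most four corners.

*Proof.* Start with any diagram $(\Sigma_0,\alpha^0,\beta^0)$. Let $M'$ be $\Sigma_0\times I$ with only the $\beta^0$-handles attached, and write $R_\pm=R_\pm(M')$. Then $M$ is obtained by attaching handles along $\alpha^0\subset R_-=\Sigma_0$. The group $H_1(M')$ is free and $H_2(M')=0$. In particular, $\phi|_{M'}$ has an integral lift $\hat\phi$.

*A dual surface.* For each curve of $\alpha^0$, choose a proper arc in $R_-$ crossing it once and missing the other curves. These arcs can be taken disjoint. After subtracting parallel copies of them, $\hat\phi|_{R_-}$ vanishes near the arcs and $\alpha^0$, so it is dual to a one-manifold in their complement. Open the closed components of this one-manifold by finger moves to the boundary.

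Thus $\hat\phi|_{R_-}$ is dual to a system $b_-$ of disjoint arcs, each meeting $\alpha^0$ at most once. It follows that every component of $R_-\setminus(\alpha^0\cup b_-)$ meets $\partial R_-$.

Extend $b_-$ to an oriented surface $F\subset M'$ dual to $\hat\phi$ and vertical along the sutures. Discard its closed components, which are null-homologous. Open the circles of $F\cap R_+$ by finger moves across the sutures. This only adds small trivial arcs to $b_-$. Now $b_+=F\cap R_+$ also consists of arcs, and $F$ is obtained from a collar of $b_+$ by attaching bands.

*Ordering the bands.* Subdivide each band into three by placing two new arcs of $b_+$ on its sides. Choose the sides so that, on both new arcs, the middle band is attached after the outer one. Abstractly, this only increases the number of alternating $b_\pm$ arcs on each circle of $\partial F$. It is therefore realized by further small fingers near the sutures.

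Order the outer bands by their attaching points on the old arcs, and put the middle bands last. Along every arc of $b_+$, the bands now occur in strictly increasing order.

*The diagram.* Take a Morse function on $F$ with one saddle for each band. Choose its flow so that each point of $b_-\cap\alpha^0$ flows to the initial portion of an arc of $b_+$, before all the bands. This is arranged by sliding the point towards the initial end of its arc of $b_-$. Distinct points then reach distinct arcs.

Extend to a self-indexing Morse function on $M'$ with flow tangent to $F$, so that the critical points on $F$ are the saddles and have index one. Every component of $M'\setminus F$ meets both $R_-$ and $R_+$. So the critical points of index zero and three can be cancelled away from $F$, as in the usual construction of bordered diagrams [Za, §4].

Let $\Sigma$ be the middle level and $c=F\cap\Sigma\cong b_+$. Let $\beta$ be the descending circles. Let $\alpha$ consist of the ascending circles together with $\alpha^0$, flowed up to $\Sigma$. This is a diagram for $M$ satisfying $c\cap\beta=\emptyset$, (1) and (3).

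The flow identifies $\Sigma\setminus(\alpha\cup c)$ with $R_-\setminus(\alpha^0\cup b_-)$ minus finitely many points. It identifies $\Sigma\setminus(\beta\cup c)$ with $R_+\setminus b_+$ minus finitely many points. This gives (2).

Each saddle circle is cut into a $+$ half and a $-$ half. For (4), list first the $-$ halves in reverse band order, then the pieces of $\alpha^0$, then the $+$ halves in band order.

By (2), $\Sigma'$ is a bordered sutured diagram. Its arc diagram is nondegenerate, because a closed component after surgery would contradict (4). Zarev [Za, Proposition 4.17] shows that (5) can be achieved by isotopies and handleslides of $\beta$ and by stabilizations. These moves preserve (1)–(4). ∎

Fix such a diagram, with $n\ge3$. By (2), a region of $\Sigma'$ that misses $\partial\Sigma$ and touches $c^\pm$ has sides $c^\pm,\alpha,\beta,\alpha$. Hence $\mathcal H$ is nice.

Since $\phi$ vanishes on $\alpha$, no $\alpha$-circle meets $c$ exactly once. So $a(k^+)\ne a(k^-)$ for every $k$.

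## 4. The signed strands category

We now work with the $p$ disjoint copies $\Sigma'\times G$. Put $W=\mathbb R^{\beta\times G}$.

### 4.1 The category

A *state* $s$ is a set of $np$ pieces containing all the uncut circles. A *frame* for $s$ is a signed permutation isometry $\iota:W\to\mathbb R^s$. For an endpoint $i$, let $v_i=\pm a(i)$ be the unit vector directed towards $i$.

Recall the strand diagrams of [LOT1, Za]. A diagram $a:s\to s'$ consists of moving strands $i\to j$, with $i<j$ on one interval. These start on distinct arcs of $s$ and end on distinct arcs of $s'$. The remaining pieces are stationary. A stationary arc stands for the sum of a horizontal strand at either of its ends.

Products are concatenations, and vanish if endpoints mismatch or two strands cross twice. We write $ab$ for "first $b$, then $a$". The differential resolves one crossing, keeping the terms with exactly one crossing fewer.

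A diagram gives an isometry $f_a:\mathbb R^s\to\mathbb R^{s'}$, which sends $v_i$ to $v_j$ for each strand $i\to j$ and fixes the stationary pieces.

Let $\mathcal B$ be the category whose objects are framed states. Its morphisms are spanned by pairs $(a,u)$, with $u\in L(\iota'^{-1}f_a\iota)$, and are graded by $|u|$. Set
$$(a,u)(b,u')=(ab,uu'),\qquad d(a,u)=\sum_\chi(a_\chi,\nu_\chi u).$$
Here $a_\chi$ is the resolution of the crossing $\chi$. If the two strands of $\chi$ end at $j<l$, then $\nu_\chi=\iota'^{-1}\nu_{jl}$. The group $G$ acts by permuting sheets, by conjugation on frames, and by the induced automorphisms of the Clifford algebra of $W$.

The category is generated by changes of frame and by diagrams with one moving strand. To see this, first move the strand whose final arc has greatest height. By Lemma 2(4), that arc is vacant and no double crossing arises.

**Lemma 3.** $\mathcal B$ is a dg category.

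*Proof.* A nonzero term of $(da)b$ or $a(db)$ exchanges the ends of two strands of the concatenation.

If these strands cross once, counting crossings shows that $ab\ne0$ and that the term occurs in $d(ab)$. Every term of $d(ab)$ arises in this way. The signs agree by (1), since a factor in which the pair does not cross preserves its order.

If the strands cross twice, the term occurs in both $(da)b$ and $(-1)^{|a|}a(db)$. The signs are opposite by (1), since $a$ reverses the order of the pair. This proves the Leibniz rule.

It now suffices to check $d^2=0$ on one moving strand. Breaking the strand at two points in the two possible orders gives opposite signs, by (2). ∎

Let $\mathcal J\subset\mathcal B$ be the dg ideal spanned by diagrams covering some segment at least twice. Here a *segment* lies between consecutive endpoints. Put $\bar{\mathcal B}=\mathcal B/\mathcal J$.

**Lemma 4.** Every morphism complex of $\mathcal J$ is acyclic.

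*Proof.* We use the matching of [Zh, §3.2], which adapts [LOT2, §4]. Fix the multiplicities. On an interval where they exceed one, let $i$ be the bottom of the lowest multiply covered segment. One moving strand starts at $i$, and exactly one passes over $i$. Call a diagram *crossed* if these two strands cross.

Exchanging their ends is a bijection from crossed to uncrossed diagrams. It is a term of $d$, because only horizontal strands start between them.

No other resolution takes a crossed diagram to an uncrossed one. Such a resolution would exchange the outer strand with a strand nested inside the one starting at $i$, and so would remove more than one crossing.

Thus $d$ has rank at least half the dimension of the complex. ∎

In $\bar{\mathcal B}$, every crossing involves a horizontal strand. So $d=\sum_id_i$, where $d_i$ resolves the crossing at the endpoint $i$. Double crossings cannot occur in multiplicity one, so the proof of Lemma 3 shows that each $d_i$ is a derivation.

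### 4.2 The module

A generator $x$ in state $s$ has one point on each $\beta$-circle and one on each piece of $s$. Put
$$N(s,\iota)=\bigoplus_xL(\iota^{-1}w_x).$$
Let $\partial$ count polygons in the interior of $\Sigma'\times G$, with the signs of §2.2.

The *depth* of an intersection point from an endpoint $i$ is its position along $a(i)$, counted from $i$. The *strip* of a segment is the maximal row of quadrilateral regions missing $\partial\Sigma$ that starts at the segment and continues across $\beta$-edges.

A diagram $a$ acts on $x$ when both of the following hold.

* For each moving strand $i\to j$, every strip between $i$ and $j$ has length at least the depth of $x$ from $i$.
* Whenever strands starting at $i<k$ cross, the depth from $i$ is smaller than the depth from $k$. Here a stationary arc is counted at both of its ends.

In that case $ax$ moves each point along its $\beta$-curve to the same depth from $j$. Otherwise $ax=0$. Thus one moving strand counts an empty half-rectangle. Since $w_{ax}=f_aw_x$, we can set $(a,u)(x,u')=(ax,uu')$.

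If an arc has ends $i$ and $i'$, the strip above $i$ and the strip below $i'$ run along the same side of it. These strips have the following property:

> $(*)$ They cannot both reach the same intersection point of the arc.

Otherwise they would form a component of $\Sigma'\setminus\alpha$ missing $\partial\Sigma$.

**Lemma 5.** $N$ is a $G$-equivariant dg $\mathcal B$-module.

*Proof. Associativity.* By $(*)$, a point arriving through one end of an arc cannot leave through the other. So mismatched endpoints act by zero. A double crossing imposes contradictory inequalities on depths, so it also acts by zero.

In the remaining cases, the conditions for $a(bx)$ and $(ab)x$ agree, except for conditions at the unused end of an arc that moves in only one factor. Those hold automatically by $(*)$, since a strand passing over that end uses the strips on both sides.

*The differential.* Close up every $\alpha$-arc through a band attached at its ends. Given a set $V$ of pieces, plumb an annulus onto the band of each arc outside $V$, and take its core as a new $\beta$-circle. For $V=s$, the result is a nice sutured diagram whose complex is $N(s,\iota)$. Hence $\partial^2=0$.

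*The Leibniz rule.* For changes of frame this is (1). For one strand $i\to j$ starting in state $s$, take $V=s\cup\{a(j)\}$. Add one more $\beta$-curve, running just inside the interval containing $i,j$ and closed up through a band.

The diagram is again nice. Its generators consist of a point of the new curve on some $a(k)\in V$, together with a generator in the state $s_k=V\setminus\{a(k)\}$. The polygons with an edge on the new curve are the half-rectangles of the strands $k\to l$, which take $s_l$ to $s_k$.

Choose frames of the $s_k$ whose extensions by $v_k$ all give the same orientation of $\mathbb R^V$. Identify $\mathbb R^V$ with $W\oplus\mathbb R$, and lift these extensions to elements $q_k$ of $\mathrm{Spin}$. Under $u\mapsto q_ku$, the differential of the new diagram becomes $\partial+\sum_{k<l}P_{kl}$, where
$$P_{kl}=(k\to l,\ q_k^{-1}\nu_{kl}q_l).$$
The Clifford element here covers an isometry fixing the extra coordinate, so it lies in $\mathrm{Pin}(W)$. Since the differential squares to zero,
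$$\partial P_{ij}+P_{ij}\partial=-\sum_{i<k<j}P_{ik}P_{kj}.$$
By (2), the right side is $dP_{ij}$. ∎

## 5. Regluing

For $e\in\{0,1\}$, let $\mathcal H_e$ be obtained by gluing $(c^+,g)$ to $(c^-,g+e)$ for all $g\in G$. Then $\mathcal H_1$ is a nice diagram for $\tilde M$, and $\mathcal H_0$ is $p$ copies of $\mathcal H$. Clifford multiplication gives an equivariant isomorphism
$$C(\mathcal H)^{\otimes p}\cong C(\mathcal H_0). \tag{3}$$

Choose a function $\lambda$ from the pieces of $\mathcal H$ to $G$ with $\lambda(a(k^+))=\lambda(a(k^-))+1$. This is possible because $\phi$ vanishes on $\alpha$. Label the lifts of each $\alpha$-circle so that the piece $(a,g)$ lies on lift number $g+e\lambda(a)$.

A state is *$e$-admissible* if it has exactly one piece on each $\alpha$-circle of $\mathcal H_e$. The labelling gives such a state a frame $\iota^e_s$. For a $\mathcal B$-module $X$, put
$$X_e=\bigoplus_{s\ e\text{-admissible}}X(s,\iota_s^e).$$
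Grade $X_e$ by the *height* $\sum_{a\in s}\mathrm{ht}(a)$.

A *chord* $\xi=([i,j],g)$ consists of two points $i<j$ of $c\cap\alpha$ on one component of $c$, and a sheet $g$. Let $E_\xi$ be the sum, over $e$-admissible states, of the diagrams with the two moving strands
$$(i^+,g)\to(j^+,g),\qquad(j^-,g+e)\to(i^-,g+e).$$
Give it the Clifford element $\nu_{ij}$. Here $v_i,v_j$ are the directions in which the two circles of $\mathcal H_e$ cross the cut from $+$ to $-$.

Put $\delta_e=\sum_\xi E_\xi$. This is the analogue of the element defining the Koszul-dualizing bimodule $\widehat{CFDD}(\mathbb I)$. It is $G$-invariant and strictly raises height.

**Lemma 6.**

(a) If $\xi$ and $\eta$ do not abut end to end, then $E_\xi E_\eta+E_\eta E_\xi=0$.

(b) Suppose the point $(k,g)$ splits $\xi$ into a lower chord $\xi'$ and an upper chord $\xi''$. The resolutions of $E_\xi$ at $(k^+,g)$ and at $(k^-,g+e)$ are $-E_{\xi'}E_{\xi''}$ and $-E_{\xi''}E_{\xi'}$ respectively.

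(c) We have $d\delta_e+\delta_e^2=0$ in $\mathcal B$, and $C(\mathcal H_e)=(N_e,\partial+\delta_e)$.

*Proof.* (a) If the two chords involve a common circle, a nonzero product requires a strand of the second factor to start where a strand of the first ends. The chords then abut. So we may assume that four distinct circles are involved.

If the chords interleave, each product has a double crossing on one side of the cut. Otherwise both orders give the same diagram. The two Clifford vectors are orthogonal, so they anticommute.

(b) In $E_{\xi'}E_{\xi''}$, the strands concatenate on the $-$ side and are broken at $k^+$ on the $+$ side. The other order is symmetric. The signs are the two identities (2), since both the order and the outward directions are reversed on $c^-$.

(c) The equation follows from (a) and (b).

By Lemma 2(2), a bigon cannot meet the cut, and a rectangle can meet it only in one arc joining its two $\alpha$-edges. A rectangle that does so splits into the two half-rectangles counted by some $E_\xi$.

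Conversely, two such half-rectangles form a positive domain of Euler measure zero containing no stationary point. By $(*)$, its corners are covered nowhere else. So it has index one by Lipshitz's formula [Li], and is a polygon. Its vector $\nu(R)$ is $\nu_{ij}$. ∎

We now pass to multiplicity one. Write $\mathrm{Bar}$ for the two-sided bar construction, and put $\bar N=\mathrm{Bar}(\bar{\mathcal B},\mathcal B,N)$. There are module maps
$$N\longleftarrow\mathrm{Bar}(\mathcal B,\mathcal B,N)\longrightarrow\bar N.$$
The first is an equivariant homotopy equivalence of underlying complexes. The kernel of the second is filtered by bar length, with finite-dimensional subquotients that are acyclic by Lemma 4. So (T1), (T3) and (T5) give
$$T(C(\mathcal H_e))\cong T(\bar N_e,\partial+\delta_e). \tag{4}$$

## 6. The homotopy

### 6.1 An algebra acting in both gluings

Let $\Gamma$ be the unital algebra generated by odd elements $[\xi]$, one for each chord. We impose two relations: disjoint chords anticommute, and any monomial covering a segment twice is zero.

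For a point $\kappa=(k,g)$, define odd derivations by
$$d^+_\kappa[\xi]=-[\xi'][\xi''],\qquad d^-_\kappa[\xi]=-[\xi''][\xi']$$
when $\kappa$ splits $\xi$ as in Lemma 6, and by zero otherwise. A check on generators shows that these derivations anticommute. Their sum is a differential $d$, and $\delta=\sum[\xi]$ satisfies $d\delta+\delta^2=0$.

By Lemma 6, the assignment $\rho_e[\xi]=E_\xi$ defines an equivariant dg homomorphism from $\Gamma$ to the $e$-admissible part of $\bar{\mathcal B}$. It satisfies
$$\rho_e\,d^+_{k,g}=d_{k^+,g}\,\rho_e,\qquad\rho_e\,d^-_{k,g}=d_{k^-,g+e}\,\rho_e. \tag{5}$$
Thus $\bar N_e$ is a $\Gamma$-module. The change of height under $E_\xi$ is independent of $e$ and additive in $\xi$, so it defines a height grading on $\Gamma$.

Let $\Gamma_S$ be the part of $\Gamma$ supported on a set $S$ of segments. Let $\tau_S$ be the product of the maximal chords of $S$, in some fixed order. A nonzero monomial is determined up to sign by its chords and by the order of each abutting pair. Therefore
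$$\Gamma_S=\frac{\Lambda(d_\kappa^\pm:\ \kappa\text{ interior to }S)}{(d_\kappa^+d_\kappa^-)}\cdot\tau_S. \tag{6}$$

Let $\Gamma^\Delta$ be the sum of the $\Gamma_S$ with $S$ invariant under $G$. Let $\bar N_e^\Delta\subset\bar N_e$ be the sum over the $G$-invariant states. It is a $\Gamma^\Delta$-module. For both values of $e$, these states are the sets $s\times G$, where $s$ has one piece on each $\alpha$-circle of $\mathcal H$.

**Lemma 7.** The natural map $\mathrm{Bar}(\Gamma,\Gamma^\Delta,\bar N_e^\Delta)\to\bar N_e$ is a $T$-equivalence in each height.

*Proof.* As a right $\Gamma^\Delta$-module, $\Gamma$ splits according to the indicator function of the support, taken modulo invariant integer-valued functions. The zero class gives $\Gamma^\Delta$.

The group $G$ permutes the other classes freely. Indeed, if $\sigma w-w$ is invariant, summing over $G$ shows that it is zero. The corresponding part of the bar complex is therefore induced. So is $\bar N_e/\bar N_e^\Delta$.

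The remaining map $\mathrm{Bar}(\Gamma^\Delta,\Gamma^\Delta,\bar N^\Delta_e)\to\bar N^\Delta_e$ is an equivariant homotopy equivalence. Now apply (T1) and (T2). ∎

### 6.2 Comparing the two actions

Write $W=\mathbb R^n\otimes\mathbb R[G]$. Let $Q_m\in\mathrm{Spin}(W)$ be the unique odd-order lift of the cyclic shift in block $m$. These elements commute with each other and are fixed by $G$.

Suppose $s$ has the piece $s_m$ on circle $m$. The diagram with no moving strands, together with the element
$$q_s=\prod_mQ_m^{-\lambda(s_m)},$$
is an even invariant isomorphism $(s\times G,\iota^1)\to(s\times G,\iota^0)$. It is killed by every $d_i$. Use these isomorphisms to identify the complexes $\bar N_1^\Delta$ and $\bar N_0^\Delta$.

**Lemma 8.** On invariant states, $\rho_1(\tau_S)=\rho_0(\tau_S)$ for every invariant $S$.

*Proof.* It suffices to treat $\tau=\prod_g[([i,j],g)]$. For either $e$, the element $\rho_e(\tau)$ is nonzero on $s\times G$ exactly when $s$ contains $a(i^+)$ and $a(j^-)$. It then has the same $2p$ strands. It remains to compare Clifford elements.

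Write $Q_i,Q_j$ for the lifts belonging to the circles through $i,j$. These circles are distinct by Lemma 2(3). Put $Q=Q_i^{\lambda(a(i^+))}Q_j^{\lambda(a(j^+))}$. The Clifford element of $\rho_0(\tau)$ is
$$\omega=\prod_g\frac{v_i\otimes g-v_j\otimes g}{\sqrt2},$$
and that of $\rho_1(\tau)$ is $Q\omega Q^{-1}$.

Up to a common factor commuting with $\omega$, the source identification is $Q^{-1}Q_j$ and the target identification is $Q^{-1}Q_i$. So $\rho_1(\tau)$ becomes $Q_i\omega Q_j^{-1}$.

The element $\omega Q_j\omega^{-1}$ is an odd-order lift of the shift in the block of $i$, so it equals $Q_i$. Hence $Q_i\omega Q_j^{-1}=\omega$. ∎

An invariant admissible state cannot contain lifts of both $a(k^+)$ and $a(k^-)$. By (5), both actions of $\Gamma^\Delta$ therefore factor through the quotient
$$\Gamma^\flat=\Gamma^\Delta\Big/\sum_{k,g,g'}d^+_{k,g}d^-_{k,g'}\Gamma^\Delta .$$

For disjoint invariant sets $S,S'$, multiplication in the description (6) is given by
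$$(f\tau_S)(f'\tau_{S'})=(-1)^{|f'||\tau_S|}ff'(\tau_S\tau_{S'}),\qquad\tau_S\tau_{S'}=\pm\Big(\prod_kD_k^{\pm}\Big)\tau_{S\cup S'}. \tag{7}$$
Here $D_k^\pm=\prod_gd^\pm_{k,g}$, and there is one such factor for each point $k$ where $S$ and $S'$ abut. In particular, $\Gamma^\flat$ is a dg algebra.

Let $\sigma_k$ act on (6) by $d^-_{k,g}\mapsto d^-_{k,g+1}$, fixing $\tau_S$ and the other variables. It fixes $D_k^-$, because a $p$-cycle is even. By (7), it is an equivariant dg automorphism of $\Gamma^\flat$. Lemma 8 and (5) now give
$$\rho_1=\rho_0\circ\prod_k\sigma_k\quad\text{on }\Gamma^\flat. \tag{8}$$

### 6.3 Each local rotation is homotopic to the identity

**Lemma 9.** Let $\Lambda$ be the exterior algebra on generators $y_g$, $g\in G$, with differential given by multiplication by $\sum_gy_g$. There is an equivariant map $h$ of degree $-1$ such that
$$dh+hd=\sigma-1,\qquad h(\Lambda^0)=h(\Lambda^1)=h(\Lambda^p)=0.$$

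*Proof.* The complex $\Lambda$ is exact. Its end terms are trivial modules. Its other terms are free over $A=\mathbb F[G]=\mathbb F[z]/(z^p)$, where $z=\sigma-1$.

So $\Lambda^1\to\dots\to\Lambda^{p-1}$ is the beginning of a free resolution of $\mathbb F$, with one-dimensional kernel on the left. It is therefore the direct sum of a contractible complex and the beginning of the minimal resolution,
$$A\xrightarrow{z}A\xrightarrow{z^{p-1}}A\xrightarrow{z}\cdots\xrightarrow{z}A.$$

This has $p-1$ terms. Since $p-1$ is even, each term meets exactly one of the arrows labelled $z$. The identity maps running backwards along those arrows form a null-homotopy of $z$. On the contractible summand, $z$ is also null-homotopic. Extend by zero to all of $\Lambda$. ∎

Write an element of (6) as $f_1f_2\tau_S$, where $f_1$ involves only the variables $y_g=d^-_{k,g}$ and $f_2$ involves only the others. Define
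$$h_k(f_1f_2\tau_S)=h(f_1)f_2\tau_S.$$
This is well defined on $\Gamma^\flat$, because $h$ never produces a constant term. It satisfies
$$dh_k+h_kd=\sigma_k-1,\qquad h_k(xy)=h_k(x)y+(-1)^{|x|}\sigma_k(x)h_k(y). \tag{9}$$

The first identity is Lemma 9. For the second, use (7). If $k$ is interior to the support of one factor, then $\sigma_k$ fixes the other factor and $h_k$ kills it, and the identity is the Koszul sign rule. Otherwise the part $f_1$ of $xy$ is $1$ or $D_k^-$, and both sides vanish.

### 6.4 Proof of Theorem A

Let $\rho$ be any equivariant action of $\Gamma^\flat$ on a complex $X$. The identities (9) say that the identity of $X$, with the single higher term $\rho h_k$, is an $A_\infty$ isomorphism between the actions $\rho$ and $\rho\sigma_k$. It induces an isomorphism between the two bar complexes $\mathrm{Bar}(\Gamma,\Gamma^\Delta,X)$, of the form
$$b[a_1|\cdots|a_m]x\ \longmapsto\ b[a_1|\cdots|a_m]x\ \pm\ b[a_1|\cdots|a_{m-1}]\,\rho(h_ka_m)x.$$
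This map is $\Gamma$-linear, equivariant and height-preserving.

Applying this once for each $k$, and using (8), gives
$$\mathrm{Bar}(\Gamma,\Gamma^\Delta,\bar N_1^\Delta)\cong\mathrm{Bar}(\Gamma,\Gamma^\Delta,\bar N_0^\Delta).$$
Divide both sides by the submodule of elements higher than every state, so that the height grading is finite. Then add $\delta$ to the differentials. Lemma 7, (T5), (4) and (3) give
$$T(C(\mathcal H_1))\cong T(C(\mathcal H)^{\otimes p}). \tag{10}$$
By (T4), the right side has dimension $2\dim SFH(M,\gamma)$. By (T3), the left side has dimension at most $2\dim SFH(\tilde M,\tilde\gamma)$. This proves the first inequality.

For the refinement, extend the map from cellular one-cycles of $\Sigma$ to $H_1(M)$ to a homomorphism $\eta$ on all cellular one-chains. Choose a base point on each curve. For $z\in\alpha$, let $\eta_\alpha(z)$ be $\eta$ of a path along $\alpha$ from the base point to $z$. Define $\eta_\beta$ in the same way. Grade a generator by
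$$\mathrm{gr}(x)=\sum_{z\in x}\big(\eta_\alpha(z)-\eta_\beta(z)\big)\in H_1(M),$$
after projecting its points to $\Sigma$.

Polygons preserve $\mathrm{gr}$. A strand $i\to j$ changes it by $\eta_\alpha(j)-\eta_\alpha(i)-\eta([i,j])$, which is additive in the strand. So $\mathcal B$ and $N$ are graded by $H_1(M)$. The two strands of $E_\xi$ have opposite degrees. Hence all the maps above, and therefore (10), preserve $\mathrm{gr}$.

With a common sign convention, differences of $\mathrm{gr}$ on $\mathcal H$ are differences of $\mathrm{Spin}^c$ structures, and on $\mathcal H_1$ they are $\pi_*$ of such differences. The full preimage of a generator $x$ represents $\pi^*\mathfrak s(x)$ and has degree $p\,\mathrm{gr}(x)$. Applying (T3) and (T4) in each degree gives the refined inequality. ∎

## 7. Branched covers

**Proof of Theorem B.** Knot Floer homology is $SFH$ of the exterior with two meridional sutures [J]. The cover of this sutured manifold, of degree $d=p^r$, is the corresponding exterior of $\tilde K$.

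The Seifert surface $F$ lifts homeomorphically to a Seifert surface $\tilde F$. So the Alexander gradings satisfy $A(\pi^*\mathfrak s)=A(\mathfrak s)$, and $\pi_*u\cdot F=d\,(u\cdot\tilde F)$ for every class $u$. Apply Theorem A with $U=\{u:u\cdot F=d(a-A(\mathfrak s_0))\}$. ∎

For a closed or balanced sutured manifold $X$, let $X^\circ$ be $X$ minus a ball, with one suture on the new sphere. If $X$ is closed, then $SFH(X^\circ)=\widehat{HF}(X)$. If $X$ is sutured, then
$$\dim SFH(X^\circ)=2\dim SFH(X). \tag{11}$$
Indeed, add a puncture in a boundary region, encircled by an $\alpha$-curve and a $\beta$-curve meeting twice. The two new bigons have opposite vectors $\nu$, so they cancel.

Let $K\subset X$ be a knot with meridian $\mu$ and a longitude $\ell$. Let $X_{m/q}$ be its exterior, with two sutures of slope $m\mu+q\ell$. The next lemma uses the winding picture of [OS].

**Lemma 10.** Suppose $K$ pairs trivially with $H_2(X)$, and fix $q\ge1$. As $m\to\infty$ through integers prime to $q$,
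$$\dim SFH(X_{m/q})=m\dim SFH(X^\circ)+O(1).$$

*Proof.* Choose a diagram for $X^\circ$ with $\beta_n=\mu$, such that compressing the other $\beta$-curves exhibits $\partial N(K)$ as a torus containing the new puncture $z$. Make it nice by moves on the $\alpha$-curves and stabilizations, using [Za, Proposition 4.17] with the two families exchanged.

Replace $\mu$ by a curve $\zeta$ of slope $m\mu+q\ell$. It consists of $q$ spirals in a thin annulus around $\mu$, and $q$ fixed arcs outside the annulus. Let one of these arcs pass through $z$, splitting it into two punctures. This is a diagram for $X_{m/q}$.

The boundary of a domain cannot pass between the two punctures. In particular, all periodic domains come from the old diagram, so the new diagram is admissible.

Collapse the annulus onto $\mu$. Each old generator has $m+O(1)$ lifts, and there are only $O(1)$ other generators.

By hypothesis, some rational cohomology class of the exterior takes the value $1$ on $\mu$. Represent it by a closed form on the Heegaard surface, and integrate over the boundary of a domain. The form is exact on every curve other than $\mu$ and $\zeta$. So there is a constant $C$, independent of $m$, such that the boundary of any domain winds at most $C$ times along $\mu$ or along the spirals. In the old diagram, the $\mu$-boundary of a domain is moreover determined by its two generators.

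Fix an old generator $x$, and a lift $x'$ more than $C+1$ turns from the ends of its spiral. Every domain from $x'$ has its $\zeta$-boundary in that spiral, and collapses to a domain from $x$. Conversely, every domain from $x$ lifts uniquely. So collapsing identifies the generators and domains in the $\mathrm{Spin}^c$ class of $x'$ with those in the class of $x$.

Collapsing preserves positivity. It also preserves the index, since it is a homotopy of the Lagrangian boundary conditions. The positive index-one domains in the class of $x'$ are therefore exactly the lifts of the old polygons. These lifts are polygons, and have the same signs by Lemma 1.

Thus each old $\mathrm{Spin}^c$ summand occurs $m+O(1)$ times as a direct summand of the new complex. Only $O(1)$ generators remain. ∎

**Proof of Theorem C.** Put $d=p^r$, and let $K_1,\dots,K_b$ be the components of $L$. Each meridian $\mu_i$ generates the deck group, so we can choose a longitude $\ell_i$ that maps to zero. Give the exterior of $L$ two sutures of slope $m_i\mu_i+\ell_i$ on each torus, with $p\nmid m_i$.

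The preimage of each suture is connected, and has slope $m_i\tilde\mu_i+d\tilde\ell_i$. Each lift $\tilde K_i$ pairs trivially with $H_2(\tilde Y)$, because $d\,(S\cdot\tilde K_i)=\pi_*S\cdot K_i=0$.

Apply Theorem A to the two exteriors and divide by $m_1\cdots m_b$. Let $m_b,\dots,m_1$ tend to infinity in turn. Lemma 10 and (11) give
$$2^{b-1}\dim\widehat{HF}(\tilde Y)\ge2^{b-1}\dim\widehat{HF}(Y).\qquad∎$$

**Proof of Corollary D.** The cover of $Y^\circ$ is $\tilde Y$ minus $p$ balls. The first claim therefore follows from Theorem A and (11).

If the cover is not induced by a $\mathbb Z$-cover, its class is nonzero on some rationally null-homologous knot $K$. The preimage of $K$ is connected and rationally null-homologous. A suture of slope $m\mu+\ell$ has connected preimage, of slope $pm\tilde\mu+\tilde\ell$. Apply Theorem A and Lemma 10, and let $m\to\infty$. ∎

## References

* [AM] M. Abouzaid, C. Manolescu, *Canonical orientations in Heegaard Floer theory*, arXiv:2510.20062.
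* [BLM] E. Bao, T. Lawson, C. Y. Mak, *Localization of Lagrangian Floer homology for $\mathbb Z_p$-actions*, arXiv:2610.14468.
* [G] É. Gallais, *Sign refinement for combinatorial link Floer homology*, Algebr. Geom. Topol. 8 (2008).
* [H] K. Hendricks, *A rank inequality for the knot Floer homology of double branched covers*, arXiv:1107.2154.
* [HLL] K. Hendricks, T. Lidman, R. Lipshitz, *Rank inequalities for the Heegaard Floer homology of branched covers*, arXiv:2007.03023.
* [J] A. Juhász, *Holomorphic discs and sutured manifolds*, Algebr. Geom. Topol. 6 (2006).
* [KL] Ç. Karakurt, T. Lidman, *Rank inequalities for the Heegaard Floer homology of Seifert homology spheres*, arXiv:1310.0760.
* [La] T. Large, *Equivariant Floer theory and double covers of three-manifolds*, arXiv:1910.12119.
* [Li] R. Lipshitz, *A cylindrical reformulation of Heegaard Floer homology*, Geom. Topol. 10 (2006).
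* [LM] T. Lidman, C. Manolescu, *Floer homology and covering spaces*, arXiv:1603.00584.
* [LOT1] R. Lipshitz, P. Ozsváth, D. Thurston, *Bordered Heegaard Floer homology*, Mem. Amer. Math. Soc. (2018).
* [LOT2] R. Lipshitz, P. Ozsváth, D. Thurston, *Bimodules in bordered Heegaard Floer homology*, Geom. Topol. 19 (2015).
* [LT] R. Lipshitz, D. Treumann, *Noncommutative Hodge-to-de Rham spectral sequence and the Heegaard Floer homology of double covers*, arXiv:1203.2963.
* [OS] P. Ozsváth, Z. Szabó, *Holomorphic disks and knot invariants*, Adv. Math. 186 (2004).
* [OSS] P. Ozsváth, A. Stipsicz, Z. Szabó, *Combinatorial Heegaard Floer homology and sign assignments*, arXiv:1301.0480.
* [S] P. Seidel, *Fukaya categories and Picard–Lefschetz theory*, EMS, 2008.
* [SW] S. Sarkar, J. Wang, *An algorithm for computing some Heegaard Floer homologies*, Ann. of Math. 171 (2010).
* [Za] R. Zarev, *Bordered Floer homology for sutured manifolds*, arXiv:0908.1106.
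* [Zh] B. Zhan, *Explicit Koszul-dualizing bimodules in bordered Heegaard Floer homology*, arXiv preprint, 2014.
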